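\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question*}{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\nx}[1]{\|#1\|_{2,X}}
\newcommand{\nt}[1]{\|#1\|_{2,\tau}}

\numberwithin{equation}{section}

\title[Unitary orbits in tracially complete C$^*$-algebras]{Unitary orbits in II$_1$ factors and tracially complete C$^*$-algebras}
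\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A II$_1$ factor, or the uniform tracial completion of a $\Z$-stable C$^*$-algebra, carries both an operator norm and a 2-norm. We prove that these norms define the same notion of approximate unitary equivalence for $^*$-homomorphisms from an arbitrary C$^*$-algebra. Consequently, traces classify maps out of separable nuclear C$^*$-algebras in operator norm, without the universal coefficient theorem, and two operators in the hyperfinite II$_1$ factor $\RR$ are approximately unitarily equivalent exactly when they have the same $^*$-moments. We also show that these completions have trivial $K_1$, and that a tracially complete C$^*$-algebra is McDuff if and only if it is separably $\Z$-stable. In particular, $\RR$ is separably $\Z$-stable.
\end{abstract}

\maketitle

\section{Introduction}
\renewcommand{\thetheorem}{\Alph{theorem}}

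Two $^*$-homomorphisms $\phi,\psi:A \to \M$ into a unital C$^*$-algebra are \emph{approximately unitarily equivalent} if $\psi$ is a point-norm limit of maps $u\phi(\cdot)u^*$ with $u \in \M$ unitary. They are \emph{asymptotically unitarily equivalent} if the limit can be taken along a norm-continuous path of unitaries $(u_t)_{t \geq 1}$. The model classification result is Voiculescu's theorem: unital representations $\phi$ and $\psi$ of a separable C$^*$-algebra on $\ell^2$ are approximately unitarily equivalent precisely when $\phi(a)$ and $\psi(a)$ always have the same rank (\cite{Vo76, Ha81}).

When $\M$ is a II$_1$ factor, one can also measure the approximation in the much weaker norm $\nt{a} = \tau(a^*a)^{1/2}$. For this norm, Connes' theorem (\cite{Co76}) shows that a map from a nuclear C$^*$-algebra is determined by its trace. The abstract approach to the Elliott classification programme starts from this fact, and then uses $KK$-theory and the universal coefficient theorem (UCT) to return to the operator norm (\cite{Sc20, CGSTW}).

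For a C$^*$-algebra $B$ with a large trace space, the part of the II$_1$ factor is played by Ozawa's \emph{uniform tracial completion} (\cite{Oz13}). This is the main example of a \emph{tracially complete C$^*$-algebra} $(\M,X)$, whose unit ball is complete for the uniform 2-norm $\nx{a} = \sup_{\tau \in X}\nt{a}$ (\cite{TC}). If $B$ absorbs the Jiang--Su algebra $\Z$ (\cite{JS99}), then $\M$ has \emph{complemented partitions of unity} (CPoU; \cite{CETWW, TC}), a tool for assembling facts about the von Neumann algebras $\pi_\tau(\M)''$ into statements about $\M$.

Statements obtained in this way come with a small $\nx{\cdot}$-error, and so they say little about $\M$ as a C$^*$-algebra. Evington overcame this obstacle for Cuntz comparison in his solution of the trace problem for $\Z$-stable C$^*$-algebras (\cite{Ev24}). Real rank zero and stable rank one were then established by Evington and Tikuisis (\cite{ET26}); see also \cite{EHSSTW}. We address the corresponding problem for classification.

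\begin{question*}[Uniqueness Problem]
If $\phi,\psi:A \to \M$ are approximately unitarily equivalent in the 2-norm, are they approximately unitarily equivalent in the operator norm?
\end{question*}

Even for II$_1$ factors, the positive answers known to us restrict the domain. Commutative domains and normal operators were treated by Ding--Hadwin and by Sherman (\cite{DH05, Sh07}); see \cite{CGNN13} for related results. The strongest theorem is due to Hua and White (\cite{HW26}). Using $KK$-theory, they show that unital injective nuclear maps from a separable exact C$^*$-algebra satisfying the UCT into a II$_1$ factor are approximately unitarily equivalent in norm once they agree on the trace.

Our main result is that the answer is positive, with no amenability hypothesis of any kind.

\begin{theorem}\label{thm:main}
Let $(\M,X)$ be a factorial tracially complete C$^*$-algebra with CPoU, or a von Neumann algebra with $X$ consisting of one faithful normal trace. Let $A$ be a separable C$^*$-algebra. For $^*$-homomorphisms $\phi,\psi:A \to \M$, the following are equivalent:
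\begin{enumerate}[(i)]
\item for each $\tau \in X$, the maps $\pi_\tau \circ \phi$ and $\pi_\tau \circ \psi$ are approximately unitarily equivalent in $\pi_\tau(\M)''$ with respect to $\nt{\cdot}$;
\item $\phi$ and $\psi$ are approximately unitarily equivalent with respect to $\nx{\cdot}$;
\item $\phi$ and $\psi$ are approximately unitarily equivalent in operator norm;
\item $\phi$ and $\psi$ are asymptotically unitarily equivalent in operator norm.
\end{enumerate}
\end{theorem}

Conditions (i)--(iii) can be tested on separable subalgebras, so they remain equivalent for arbitrary $A$. Thus the unitary orbit of any element of $\M$ has the same closure in both norms, and an approximately inner automorphism of a II$_1$ factor is always a point-norm limit of inner automorphisms.

Combining Theorem~\ref{thm:main} with Connes' theorem gives a tracial counterpart of Voiculescu's theorem.

\begin{theorem}\label{thm:classification}
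Let $(\M,X)$ be a factorial tracially complete C$^*$-algebra with CPoU, and let $\phi,\psi:A \to \M$ be $^*$-homomorphisms from a separable C$^*$-algebra. Suppose that $\pi_\tau(\phi(A))''$ is hyperfinite for all $\tau \in X$, as happens when $A$ is nuclear. Then $\phi$ and $\psi$ are asymptotically unitarily equivalent in operator norm if and only if $\tau \circ \phi = \tau \circ \psi$ for all $\tau \in X$.
\end{theorem}

The hypothesis also holds when $\phi$ is a nuclear map (\cite[Theorem~3.2.2]{Br06}). So Theorem~\ref{thm:classification} removes the UCT and exactness from the theorem of Hua and White quoted above, strengthens its conclusion, and extends it to arbitrary trace simplices. It also shows that the 2-norm uniqueness theorem of \cite{TC} holds in operator norm. Some regularity of $\M$ is necessary, since Toms has found a uniform tracial completion in which projections are not classified by traces (\cite{To26}).

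For the hyperfinite II$_1$ factor $\RR$, no condition on $A$ or on the maps remains.

\begin{corollary}\label{cor:R}
Any two $^*$-homomorphisms from a separable C$^*$-algebra into $\RR$ that agree on the trace are asymptotically unitarily equivalent in operator norm. In particular:
\begin{enumerate}[(i)]
\item $x,y \in \RR$ satisfy $\inf_u \|uxu^*-y\| = 0$, with $u$ ranging over the unitaries of $\RR$, if and only if they have the same $^*$-moments;
\item every unital $^*$-endomorphism of $\RR$ is a point-norm limit of inner automorphisms.
\end{enumerate}
\end{corollary}

Commutative domains already give new information about the completions.

\begin{theorem}\label{thm:spectral}
Let $(\M,X)$ be a type II$_1$ factorial tracially complete C$^*$-algebra with CPoU, and let $Y$ be a compact metric space. Then every unital $^*$-homomorphism $C(Y) \to \M$ is a point-norm limit of unital $^*$-homomorphisms with finite-dimensional range. Moreover, the unitary group of $\M$ is norm-connected and $K_1(\M) = 0$.
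\end{theorem}

The case of an interval recovers real rank zero from \cite{ET26}. As $K_0(\M)$ is the group of continuous affine functions on $X$ (\cite[Corollary~7.19]{TC}), the computation of $K_*(\M)$ is now complete.

Our last result concerns tensorial absorption. A II$_1$ factor is never $\Z$-stable, since it is not a tensor product of two infinite-dimensional C$^*$-algebras (\cite{Gh15}). The appropriate notion for non-separable algebras is \emph{separable $\Z$-stability}: every separable subalgebra lies in a separable $\Z$-stable one. We show that this is exactly McDuff's property (\cite{McD70}). Here $\Q$ denotes the universal UHF algebra, and factoriality is not assumed.

\begin{theorem}\label{thm:mcduff}
For a tracially complete C$^*$-algebra $(\M,X)$, the following are equivalent:
\begin{enumerate}[(i)]
\item $(\M,X)$ is McDuff;
\item for every finite $F \subseteq \M$ and $\eps > 0$, there is a unital embedding $\theta:\RR \to \M$ such that each element of $F$ is within operator norm distance $\eps$ of $\M \cap \theta(\RR)'$;
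\item $\M$ is separably $\Q$-stable;
\item $\M$ is separably $\Z$-stable.
\end{enumerate}
\end{theorem}

This applies to the uniform tracial completion of any $\Z$-stable C$^*$-algebra with compact non-empty trace space. To our knowledge, it is new even for $\RR$. Part (ii) implies that reducible operators are norm dense in every McDuff factor, whereas Shen and Shi showed that they are nowhere dense in factors without property $\Gamma$ (\cite{SS19}). Not every 2-norm approximation can be upgraded: Example~\ref{ex:gamma} gives a factor with property $\Gamma$ that has no norm-central sequence of projections of trace $\tfrac12$.

We close with an outline of the proof of Theorem~\ref{thm:main}. Suppose that $u_n\phi(\cdot)u_n^* \to \psi$ in 2-norm. The unitaries $u_n$ have no reason to converge, but the increments $u_n^*u_{n+1}$ almost commute with $\phi(A)$ in 2-norm. Each increment is therefore 2-norm close to a unitary $e^{ih_n}$ that almost commutes with $\phi(A)$ in \emph{operator norm} (Proposition~\ref{prop:key}). Cancelling these unitaries one after another turns $(u_n)$ into a 2-norm Cauchy sequence, at the cost of a summable error in operator norm. The limit exists by completeness, and in the limit the 2-norm error is zero. Only the small operator norm error is left.

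The two ingredients of Proposition~\ref{prop:key} are known. Lifting central sequences from the 2-norm to the operator norm is due to Sato and to Kirchberg--R{\o}rdam (\cite{Sa11, KR14}), and logarithms of unitaries are obtained from CPoU in \cite{CETW21, TC}. The idea of removing a 2-norm error by means of a Cauchy sequence comes from \cite{Ev24}, and correction by almost central unitaries is familiar from intertwining arguments such as \cite{EK97}. What is new is the way they are combined in Theorems~\ref{thm:path} and~\ref{thm:commutant}. Completeness is essential here, so our results do not remove the UCT from the classification of separable C$^*$-algebras.

\renewcommand{\thetheorem}{\arabic{theorem}}
\numberwithin{theorem}{section}
\section{Preliminaries}

Throughout, a trace is a tracial state, and $\omega$ is a fixed free ultrafilter on $\N$. An unadorned $\|\cdot\|$ is the operator norm.

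\subsection{Tracially complete C$^*$-algebras}

Our reference for this material is \cite{TC}.

\begin{definition}
Let $\M$ be a unital C$^*$-algebra and $X$ a non-empty compact convex subset of its trace space $T(\M)$. The pair $(\M,X)$ is \emph{tracially complete} if $\nx{\cdot}$ is a norm for which the operator norm unit ball of $\M$ is complete. It is \emph{factorial} if $X$ is a face of $T(\M)$. It has \emph{type II$_1$} if the GNS closure $\pi_\tau(\M)''$ has type II$_1$ for every $\tau \in X$.
\end{definition}

A von Neumann algebra with a faithful normal trace $\tau$ is tracially complete for $X = \{\tau\}$.

We have $\nx{a^*} = \nx{a}$ and $\nx{bac} \leq \|b\|\,\nx{a}\,\|c\|$. Hence multiplication is jointly $\nx{\cdot}$-continuous on bounded sets, and a $\nx{\cdot}$-Cauchy sequence of unitaries converges to a unitary. Complete subsets are closed, so
\begin{equation}\label{eq:lsc}
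\nx{a_n - a} \to 0 \ \text{ and } \ \sup_n\|a_n\| \leq r \quad \Longrightarrow \quad \|a\| \leq r.
\end{equation}
For self-adjoint $h$, differentiating $t \mapsto e^{ith}xe^{-ith}$ gives
\begin{equation}\label{eq:exp}
\|e^{ith}xe^{-ith} - x\| \leq |t|\,\|[h,x]\|, \qquad t \in \mathbb{R}.
\end{equation}

The \emph{ultrapower} of $(\M,X)$ is $\M^\omega = \ell^\infty(\M)/J$, where $J$ is the closed ideal of sequences with $\lim_{n \to \omega}\nx{a_n} = 0$. We regard $\M$ as the subalgebra of constant sequences. A sequence $(\tau_n)$ in $X$ defines a trace $(a_n) \mapsto \lim_{n\to\omega}\tau_n(a_n)$ on $\M^\omega$, and $X^\omega$ denotes the weak$^*$ closure of the set of such traces.

\subsection{Complemented partitions of unity}

\begin{definition}[{\cite[Definition~6.1]{TC}}]
A factorial tracially complete C$^*$-algebra $(\M,X)$ has \emph{CPoU} if the following holds. Let $S \subseteq \M$ be $\nx{\cdot}$-separable, let $a_1,\dots,a_k \in \M_+$, and let $\delta > \sup_{\tau \in X}\min_i \tau(a_i)$. Then there are pairwise orthogonal projections $q_1,\dots,q_k \in \M^\omega \cap S'$ with sum $1$ such that $\tau(a_iq_i) \leq \delta\tau(q_i)$ for all $i$ and all $\tau \in X^\omega$.
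\end{definition}

A II$_1$ factor has CPoU, as one of the $q_i$ can be taken to be $1$. If $B$ is $\Z$-stable with $T(B)$ compact and non-empty, then its uniform tracial completion is factorial, of type II$_1$, and has CPoU (\cite[Proposition~3.23 and Theorem~1.4]{TC}; see the proof of \cite[Theorem~A]{Ev24}).

We isolate the standard gluing argument in the form we need. By an \emph{expression} we mean a finite sum $P(h) = \sum_l b_l f_l(h) c_l$, where $b_l, c_l \in \M$ and $f_l \in C([-\pi,\pi])$. It can be evaluated at any self-adjoint $h$ of norm at most $\pi$ in $\M$, in $\M^\omega$, or (after applying $\pi_\tau$ to the coefficients) in $\pi_\tau(\M)''$.

\begin{lemma}\label{lem:glue}
Let $(\M,X)$ be as in Theorem~\ref{thm:main}, let $P_1,\dots,P_r$ be expressions, and let $\eps > 0$. Suppose that for every $\tau \in X$ there is a self-adjoint $h_\tau \in \pi_\tau(\M)''$ with $\|h_\tau\| \leq \pi$ and $\sum_j \nt{P_j(h_\tau)}^2 < \eps^2$. Then there is a self-adjoint $h \in \M$ with $\|h\| \leq \pi$ and $\nx{P_j(h)} < \eps$ for all $j$.
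\end{lemma}
\begin{proof}
In the von Neumann algebra case there is nothing to prove, so assume CPoU. By Kaplansky's density theorem and the strong continuity of continuous functional calculus, we may take $h_\tau \in \M$. Put $a_\tau = \sum_j |P_j(h_\tau)|^2$, so that $\tau(a_\tau) < \eps^2$. By compactness of $X$, there are $\tau_1,\dots,\tau_k \in X$ and $\delta$ with
\begin{equation}
\sup_{\tau \in X}\min_i \tau(a_{\tau_i}) < \delta < \eps^2.
\end{equation}
Apply CPoU to $a_{\tau_1},\dots,a_{\tau_k}$, with $S$ consisting of the $h_{\tau_i}$ and the coefficients of the $P_j$. The element $\bar h = \sum_i q_ih_{\tau_i} \in \M^\omega$ is self-adjoint with norm at most $\pi$, and $P_j(\bar h) = \sum_i q_iP_j(h_{\tau_i})$. Therefore
\begin{equation}
\sum_j \tau\big(|P_j(\bar h)|^2\big) = \sum_i \tau(a_{\tau_i}q_i) \leq \delta, \qquad \tau \in X^\omega.
\end{equation}
Represent $\bar h$ by self-adjoint elements $h_n$ of norm at most $\pi$. For each $j$, evaluating on a sequence of traces that attain the norms $\nx{P_j(h_n)}$ shows that $\lim_{n\to\omega}\nx{P_j(h_n)}^2 \leq \delta$. So $h = h_n$ works for $\omega$-almost all $n$.
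\end{proof}

The next result is used only for Theorem~\ref{thm:spectral}. It is the case $a = b = p$ of \cite[Theorem~3.2]{Ev24}.

\begin{proposition}\label{prop:projections}
Let $(\M,X)$ be a type II$_1$ factorial tracially complete C$^*$-algebra with CPoU. Let $p \in \M$ be a projection and $f$ a continuous affine function on $X$ with $0 \leq f(\tau) \leq \tau(p)$ for all $\tau \in X$. Then there is a projection $q \leq p$ in $\M$ with $\tau(q) = f(\tau)$ for all $\tau \in X$.
\end{proposition}

\subsection{Finite von Neumann algebras}

The two lemmas in this subsection are folklore. We include their short proofs.

\begin{lemma}\label{lem:log}
For all $m \in \N$ and $\eps > 0$ there is $\delta > 0$ with the following property. Let $N$ be a von Neumann algebra with a faithful normal trace $\tau$, let $x_1,\dots,x_m \in N$ be contractions, and let $w \in N$ be a unitary with $\nt{[w,x_j]} < \delta$ for all $j$. Then there is a self-adjoint $h \in N$ with $\|h\| \leq \pi$, $\nt{w - e^{ih}} < \eps$, and $\nt{[h,x_j]} < \eps$ for all $j$.
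\end{lemma}
\begin{proof}
Otherwise, take a counterexample for each $\delta = 1/n$ and pass to the tracial ultraproduct. This is a von Neumann algebra, in which we obtain a unitary $w$ commuting with elements $x_1,\dots,x_m$. Borel functional calculus gives a self-adjoint $h \in W^*(w)$ with $\|h\| \leq \pi$ and $e^{ih} = w$, and $h$ commutes with each $x_j$. Represent $h$ by self-adjoint elements $h_n$ of norm at most $\pi$. For $\omega$-almost all $n$, the element $h_n$ contradicts the choice of the $n$-th counterexample.
\end{proof}

\begin{lemma}\label{lem:hyperfinite}
Let $N$ be a von Neumann algebra with a faithful normal trace $\tau$, and let $\phi,\psi:A \to N$ be $^*$-homomorphisms such that $\phi(A)''$ is hyperfinite. If $\sigma \circ \phi = \sigma \circ \psi$ for every normal trace $\sigma$ on $N$, then $\phi$ and $\psi$ are approximately unitarily equivalent with respect to $\nt{\cdot}$.
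\end{lemma}
\begin{proof}
After adjoining a unit to $A$, we may assume that both maps are unital. Since $\tau \circ \phi = \tau \circ \psi$, there is a normal isomorphism $\theta:\phi(A)'' \to \psi(A)''$ with $\theta \circ \phi = \psi$. By normality, $\theta$ preserves every normal trace of $N$. So each projection $e \in \phi(A)''$ is Murray--von Neumann equivalent in $N$ to $\theta(e)$.

Let $F \subseteq A$ be finite and $\eps > 0$. Choose a unital finite-dimensional subalgebra $D \subseteq \phi(A)''$ that contains $\phi(F)$ up to $\eps$ in $\nt{\cdot}$. Let $(e^{l}_{ij})$ be matrix units for $D$, and choose partial isometries $v_l \in N$ from $e^l_{11}$ to $\theta(e^l_{11})$. The unitary $u = \sum_{l,i}\theta(e^l_{i1})v_le^l_{1i}$ implements $\theta|_D$. Hence $\nt{u\phi(a)u^* - \psi(a)} \leq 2\eps$ for $a \in F$.
\end{proof}

\subsection{The McDuff property}\label{subsec:mcduff}

Let $(\M,X)$ be tracially complete, $F \subseteq \M$ finite, and $\delta > 0$. An \emph{$(F,\delta)$-copy of $M_k$} is a unital completely positive map $\iota:M_k \to \M$ such that
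\begin{equation}
\nx{\iota(bc) - \iota(b)\iota(c)} < \delta \quad \text{and} \quad \nx{[\iota(b),x]} < \delta
\end{equation}
for all contractions $b,c \in M_k$ and all $x \in F$.

We call $(\M,X)$ \emph{McDuff} if such copies exist for all $k$, $F$ and $\delta$. By the Choi--Effros lifting theorem, this says that each $M_k$ embeds unitally in each $\M^\omega \cap F'$, which is the McDuff property of \cite[Section~5]{TC}. For a II$_1$ factor with separable predual, it is equivalent to $\M \cong \M \mathbin{\bar\otimes} \RR$ (\cite{McD70}). Uniform tracial completions of $\Z$-stable C$^*$-algebras are McDuff by \cite[Proposition~5.17]{TC}.

For $D = \Q$ or $D = \Z$, we use the following criterion (see \cite[Theorem~2.2]{TW07}). A separable unital C$^*$-algebra $B$ satisfies $B \cong B \otimes D$ if and only if there are unital $^*$-homomorphisms $\theta_n:D \to B$ with $\|[\theta_n(d),b]\| \to 0$ for all $d \in D$ and $b \in B$.

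\section{The main construction}

We begin with the lifting lemma of \cite[Lemma~2.1]{Sa11} and \cite[Theorem~3.3]{KR14}, adapted to our setting.

\begin{lemma}\label{lem:lift}
Let $(\M,X)$ be tracially complete, $F \subseteq \M$ finite, and $\eps > 0$. Every self-adjoint $h \in \M^\omega$ commuting with $F$ is represented by a sequence of self-adjoint elements $h_n \in \M$ such that $\|h_n\| \leq \|h\|$ and $\|[h_n,x]\| < \eps$ for all $n \in \N$ and $x \in F$.
\end{lemma}
\begin{proof}
Let $k \in \ell^\infty(\M)$ be a self-adjoint lift of $h$ with $\|k\| = \|h\|$. Then $[k,x] \in J$ for $x \in F$. The ideal $J$ has an approximate unit that is quasicentral in $\ell^\infty(\M)$ (\cite{Ar77}). Hence there is a positive contraction $g \in J$ with
\begin{equation}
2\|k\|\,\|[g,x]\| + \|(1-g)[k,x]\| < \eps, \qquad x \in F.
\end{equation}
The left-hand side bounds $\|[(1-g)k(1-g),x]\|$. As $g \in J$, the sequence $(1-g)k(1-g)$ is still a lift of $h$, and it has the required properties.
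\end{proof}

In the next proposition, note that the final estimate is in operator norm.

\begin{proposition}\label{prop:key}
Let $(\M,X)$ be as in Theorem~\ref{thm:main}, let $F \subseteq \M$ be finite, and let $\eps > 0$. There is $\delta > 0$ such that, for every unitary $w \in \M$ with $\max_{x \in F}\nx{[w,x]} < \delta$, there is a self-adjoint $h \in \M$ with
\begin{equation}
\nx{w - e^{ih}} < \eps \quad \text{and} \quad \max_{x \in F}\|[h,x]\| < \eps.
\end{equation}
\end{proposition}
\begin{proof}
By rescaling, we may assume that $F$ consists of contractions, say $m$ of them. Suppose the statement fails, and let $w_n$ be a counterexample for $\delta = 1/n$.

Fix $\eta > 0$. The constant in Lemma~\ref{lem:log} does not depend on the von Neumann algebra. So for all large $n$, that lemma applies with tolerance $\eta/\sqrt{m+1}$ to $\pi_\tau(w_n)$ and $\pi_\tau(F)$, simultaneously for all $\tau \in X$. Lemma~\ref{lem:glue}, applied to the $m+1$ expressions $w_n - e^{ih}$ and $[h,x]$, then gives a self-adjoint element of $\M$ of norm at most $\pi$ at which all of these expressions have uniform 2-norm less than $\eta$.

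Letting $\eta$ tend to zero slowly with $n$, we obtain self-adjoint elements $k_n \in \M$ of norm at most $\pi$ with
\begin{equation}
\nx{w_n - e^{ik_n}} \to 0 \quad \text{and} \quad \nx{[k_n,x]} \to 0, \qquad x \in F.
\end{equation}
The class $k \in \M^\omega$ of $(k_n)$ commutes with $F$. Let $(h_n)$ be the representative of $k$ provided by Lemma~\ref{lem:lift}. Both $(e^{ih_n})$ and $(w_n)$ represent $e^{ik}$, so $\nx{w_n - e^{ih_n}} < \eps$ for $\omega$-almost all $n$. Since also $\|[h_n,x]\| < \eps$ for $x \in F$, this contradicts the choice of $w_n$.
\end{proof}

We now use completeness to eliminate the 2-norm error.

\begin{theorem}\label{thm:path}
Let $(\M,X)$ be as in Theorem~\ref{thm:main}, and let $(x_j)_{j=1}^\infty$ and $(y_j)_{j=1}^\infty$ be sequences in $\M$. Suppose that for all $n \in \N$ and $\eps > 0$ there is a unitary $u \in \M$ with $\nx{ux_ju^* - y_j} < \eps$ for $j \leq n$. Then there is a norm-continuous path of unitaries $(v_t)_{t \geq 1}$ in $\M$ such that
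\begin{equation}
\lim_{t \to \infty}\|v_tx_jv_t^* - y_j\| = 0, \qquad j \in \N.
\end{equation}
\end{theorem}
\begin{proof}
Let $\delta_n$ be given by Proposition~\ref{prop:key} for the set $\{x_1,\dots,x_n\}$ and the tolerance $2^{-n}$. We may assume that $\delta_n$ decreases to zero. Choose unitaries $u_n \in \M$ with
\begin{equation}\label{eq:un}
\nx{u_nx_ju_n^* - y_j} < \tfrac12\delta_n, \qquad j \leq n,
\end{equation}
and put $w_n = u_n^*u_{n+1}$. For $j \leq n$, we have
\begin{equation}
\nx{[w_n,x_j]} = \nx{u_{n+1}x_ju_{n+1}^* - u_nx_ju_n^*} < \delta_n.
\end{equation}
Hence there are self-adjoint $h_n \in \M$ with
\begin{align}
\nx{w_n - e^{ih_n}} &< 2^{-n}, \label{eq:h1}\\
\|[h_n,x_j]\| &< 2^{-n}, \qquad j \leq n. \label{eq:h2}
\end{align}

For $n > m \geq 1$, define unitaries
\begin{equation}
v_{m,n} = u_n\,e^{-ih_{n-1}}e^{-ih_{n-2}}\cdots e^{-ih_m}.
\end{equation}
Since $u_{n+1} = u_nw_n$, we have
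\begin{equation}
v_{m,n+1} - v_{m,n} = u_n\big(w_ne^{-ih_n} - 1\big)e^{-ih_{n-1}}\cdots e^{-ih_m}.
\end{equation}
By \eqref{eq:h1}, this has uniform 2-norm less than $2^{-n}$. So for fixed $m$, the sequence $(v_{m,n})_n$ converges in $\nx{\cdot}$ to a unitary $v_m \in \M$.

Let $j \leq m$. By \eqref{eq:exp} and \eqref{eq:h2},
\begin{equation}
\|v_{m,n}x_jv_{m,n}^* - u_nx_ju_n^*\| \leq \sum_{l=m}^{n-1}\|e^{-ih_l}x_je^{ih_l} - x_j\| \leq 2^{1-m}.
\end{equation}
As $n \to \infty$, the element on the left converges in $\nx{\cdot}$ to $v_mx_jv_m^* - y_j$, by \eqref{eq:un}. Therefore \eqref{eq:lsc} gives
\begin{equation}\label{eq:vm}
\|v_mx_jv_m^* - y_j\| \leq 2^{1-m}, \qquad j \leq m.
\end{equation}

Finally, $v_{m+1,n} = v_{m,n}e^{ih_m}$ for $n > m+1$, and so $v_{m+1} = v_me^{ih_m}$. The formula $v_{m+s} = v_me^{ish_m}$, for $m \in \N$ and $s \in [0,1]$, thus defines a norm-continuous path. By \eqref{eq:exp}, \eqref{eq:h2} and \eqref{eq:vm}, we have $\|v_{m+s}x_jv_{m+s}^* - y_j\| \leq 3 \cdot 2^{-m}$ whenever $j \leq m$.
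\end{proof}

For Theorem~\ref{thm:mcduff} we run a similar iteration, in which matrix algebras converge in 2-norm while the given elements converge in operator norm. The logarithms now come from the tensor flip, so CPoU is not needed.

\begin{lemma}\label{lem:copies}
Let $(\M,X)$ be a McDuff tracially complete C$^*$-algebra. Let $F \subseteq \M$ be finite, $k \in \N$, and $\eps > 0$. There is $\delta > 0$ such that, for any two $(F,\delta)$-copies $\iota$ and $\kappa$ of $M_k$, there is a unitary $w \in \M$ with
\begin{equation}
\|w^*xw - x\| < \eps \quad \text{and} \quad \nx{w\iota(b)w^* - \kappa(b)} < \eps
\end{equation}
for all $x \in F$ and all contractions $b \in M_k$.
\end{lemma}
\begin{proof}
Suppose not, and let $(\iota_n,\kappa_n)$ be a counterexample for $\delta = 1/n$. Let $F_n$ consist of $F$ and the images of the matrix units under $\iota_n$ and $\kappa_n$. Choose an $(F_n,1/n)$-copy $\lambda_n$ of $M_k$. These sequences induce unital $^*$-homomorphisms $\iota,\kappa,\lambda:M_k \to \M^\omega$ whose ranges commute with $F$, and the range of $\lambda$ commutes with those of $\iota$ and $\kappa$.

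The flip on $M_k \otimes M_k$ is $\Ad(e^{is})$ for some self-adjoint $s \in M_k \otimes M_k$. Let $h$ and $h'$ be the images of $s$ under the $^*$-homomorphisms $b \otimes c \mapsto \iota(b)\lambda(c)$ and $b \otimes c \mapsto \lambda(b)\kappa(c)$, respectively. Then $h$ and $h'$ commute with $F$, and
\begin{equation}\label{eq:flip}
\Ad(e^{ih}) \circ \iota = \lambda, \qquad \Ad(e^{ih'}) \circ \lambda = \kappa.
\end{equation}
Choose representatives $(h_n)$ and $(h'_n)$ by Lemma~\ref{lem:lift} with tolerance $\eps/2$, and put $w_n = e^{ih'_n}e^{ih_n}$. By \eqref{eq:exp}, we have $\|w_n^*xw_n - x\| < \eps$ for all $n$ and all $x \in F$. By \eqref{eq:flip}, $\nx{w_n\iota_n(b)w_n^* - \kappa_n(b)} \to 0$ along $\omega$. The convergence is uniform on the unit ball of $M_k$, as $M_k$ is finite-dimensional. This contradicts the choice of $(\iota_n,\kappa_n)$.
\end{proof}

\begin{theorem}\label{thm:commutant}
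Let $(\M,X)$ be a McDuff tracially complete C$^*$-algebra, let $F \subseteq \M$ be finite, and let $\eps > 0$. There are a unital embedding $\theta:\RR \to \M$ and elements $x' \in \M \cap \theta(\RR)'$, for $x \in F$, such that $\|x - x'\| < \eps$.
\end{theorem}
\begin{proof}
View $\RR$ as the weak closure of the increasing union $D = \bigcup_{n \geq 1} M_{2^n}$. Let $\delta_n$ be given by Lemma~\ref{lem:copies} for $F$, $k = 2^n$ and the tolerance $2^{-n}\eps$. We may assume that $\delta_n$ decreases to zero. Choose an $(F,\delta_n)$-copy $\iota_n$ of $M_{2^n}$ for each $n$. The restriction of $\iota_{n+1}$ to $M_{2^n}$ is also an $(F,\delta_n)$-copy. So there are unitaries $w_n \in \M$ with
\begin{align}
\|w_n^*xw_n - x\| &< 2^{-n}\eps, \label{eq:w1}\\
\nx{w_n\iota_n(b)w_n^* - \iota_{n+1}(b)} &< 2^{-n}\eps \label{eq:w2}
\end{align}
for all $x \in F$ and all contractions $b \in M_{2^n}$. Put $z_1 = 1$ and $z_{n+1} = w_nz_n$.

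For $x \in F$, the sequence $z_n^*xz_n$ converges in operator norm by \eqref{eq:w1}, and its limit $x'$ satisfies $\|x - x'\| < \eps$. For $b \in D$, the sequence $z_n^*\iota_n(b)z_n$ is defined for large $n$, is bounded by $\|b\|$, and is $\nx{\cdot}$-Cauchy by \eqref{eq:w2}. Let $\theta(b) \in \M$ be its limit. Since $\delta_n \to 0$, the map $\theta:D \to \M$ is a unital $^*$-homomorphism, and
\begin{equation}
\nx{[\theta(b),x']} = \lim_{n\to\infty}\nx{z_n^*[\iota_n(b),x]z_n} = 0.
\end{equation}

As $D$ has a unique trace, $\nx{\theta(b)}$ equals the 2-norm of $b$ in $\RR$. By Kaplansky's density theorem and the completeness of the unit ball of $\M$, the map $\theta$ extends by 2-norm continuity to a unital embedding of $\RR$. The range of the extension still commutes with each $x'$.
\end{proof}

Theorem~\ref{thm:commutant} has no analogue for property $\Gamma$. The following example uses a standard spectral gap argument.

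\begin{example}\label{ex:gamma}
Let $T$ be an ergodic measure-preserving automorphism of $[0,1]$. Let the free group $\F_3 = \langle a,b,t \rangle$ act on $[0,1]$ with $a$ and $b$ acting trivially and $t$ acting as $T$. Put $N = L^\infty[0,1] \rtimes \F_3$, with canonical trace $\tau$, unitaries $u_g$, and expectation $E:N \to L^\infty[0,1]$.

The non-amenable group $\langle a,b \rangle$ acts on $\F_3 \setminus \{e\}$ by conjugation with cyclic stabilisers. The associated permutation representation is thus weakly contained in the regular one, and there is $C > 0$ with
\begin{equation}\label{eq:gap}
\nt{x - E(x)} \leq C\big(\nt{[x,u_a]} + \nt{[x,u_b]}\big), \qquad x \in N.
\end{equation}
By \eqref{eq:gap} and ergodicity, $N$ is a II$_1$ factor. It has property $\Gamma$, since Rokhlin's lemma provides almost $T$-invariant sets of measure $\tfrac12$.

Suppose that $p \in N$ is a projection with $\|[p,u_g]\| \leq \eps$ for $g \in \{a,b,t\}$, and put $f = E(p)$. Every projection $c \in L^\infty[0,1]$ commutes with $u_a$ and $u_b$. Applying \eqref{eq:gap} to $x = pc$ therefore gives
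\begin{equation}
\tau\big(c(f - f^2)\big) = \nt{(p-f)c}^2 \leq 4C^2\eps^2\tau(c).
\end{equation}
Hence $\min(f,1-f) \leq 8C^2\eps^2$ almost everywhere. We also have $\|f \circ T - f\|_\infty \leq \eps$. If $16C^2\eps^2 + \eps < 1$, it follows that $\{f < \tfrac12\}$ is $T$-invariant, and so is null or conull. Thus $\min(\tau(p),1-\tau(p)) \leq 8C^2\eps^2$. In particular, $p$ cannot have trace $\tfrac12$.
\end{example}

\section{The main theorems}

The results announced in the introduction now follow quickly.

\begin{theorem}[Theorem~\ref{thm:main}]
Let $(\M,X)$ be a factorial tracially complete C$^*$-algebra with CPoU, or a von Neumann algebra with one faithful normal trace. For $^*$-homomorphisms $\phi,\psi$ from a separable C$^*$-algebra $A$ into $\M$, conditions (i)--(iv) of Theorem~\ref{thm:main} are equivalent.
\end{theorem}
\begin{proof}
The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(ii)$\Rightarrow$(i) are immediate.

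Assume (i), and let $a_1,\dots,a_r \in A$. Every unitary in $\pi_\tau(\M)''$ has the form $e^{ih}$ with $h$ self-adjoint and $\|h\| \leq \pi$. So Lemma~\ref{lem:glue} applies, for every $\eps > 0$, to the expressions $e^{ih}\phi(a_j) - \psi(a_j)e^{ih}$. This proves (ii).

Assume (ii), and let $(a_j)$ be a dense sequence in $A$. Apply Theorem~\ref{thm:path} with $x_j = \phi(a_j)$ and $y_j = \psi(a_j)$. By density, the resulting path satisfies $\|v_t\phi(a)v_t^* - \psi(a)\| \to 0$ for all $a \in A$. This proves (iv).
\end{proof}

\begin{theorem}[Theorem~\ref{thm:classification}]
Let $(\M,X)$ be a factorial tracially complete C$^*$-algebra with CPoU. Let $A$ be separable, and let $\phi,\psi:A \to \M$ be $^*$-homomorphisms with $\pi_\tau(\phi(A))''$ hyperfinite for all $\tau \in X$. Then $\phi$ and $\psi$ are asymptotically unitarily equivalent if and only if $\tau \circ \phi = \tau \circ \psi$ for all $\tau \in X$.
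\end{theorem}
\begin{proof}
Necessity is clear. For sufficiency, fix $\tau \in X$ and a normal trace $\sigma$ on $\pi_\tau(\M)''$. Truncating the Radon--Nikodym derivative of $\sigma$ shows that $\sigma \circ \pi_\tau$ is a norm limit of traces dominated by multiples of $\tau$. As $X$ is a closed face, $\sigma \circ \pi_\tau \in X$. Hence $\sigma$ agrees on $\pi_\tau \circ \phi$ and $\pi_\tau \circ \psi$. Lemma~\ref{lem:hyperfinite} now gives condition (i) of Theorem~\ref{thm:main}.
\end{proof}

When $A$ is nuclear, $\pi_\tau(\phi(A))''$ is injective, and so it is hyperfinite by \cite{Co76}.

\begin{corollary}[Corollary~\ref{cor:R}]
The trace classifies $^*$-homomorphisms from any separable C$^*$-algebra into $\RR$ up to asymptotic unitary equivalence, and statements (i) and (ii) of Corollary~\ref{cor:R} hold.
\end{corollary}
\begin{proof}
Every von Neumann subalgebra of $\RR$ is hyperfinite (\cite{Co76}), so Theorem~\ref{thm:classification} applies. For (i), let $A$ be the universal C$^*$-algebra generated by an element of norm at most $\max(\|x\|,\|y\|)$. The maps sending the generator to $x$ and to $y$ agree on the trace exactly when $x$ and $y$ have the same $^*$-moments. For (ii), a unital $^*$-endomorphism preserves the unique trace of $\RR$. It is therefore approximately unitarily equivalent to the identity on every separable C$^*$-subalgebra.
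\end{proof}

For Theorem~\ref{thm:spectral}, it suffices to build one map with the correct traces that has the required approximations.

\begin{theorem}[Theorem~\ref{thm:spectral}]
Let $(\M,X)$ be a type II$_1$ factorial tracially complete C$^*$-algebra with CPoU, and let $Y$ be a compact metric space. Every unital $^*$-homomorphism $\phi:C(Y) \to \M$ is a point-norm limit of unital $^*$-homomorphisms with finite-dimensional range. The unitary group of $\M$ is norm-connected, and $K_1(\M) = 0$.
\end{theorem}
\begin{proof}
For each $n \geq 1$, choose a finite partition of unity $(f_{n,j})_j$ on $Y$ whose supports are non-empty and have diameter less than $2^{-n}$. Choose a point $y_{n,j}$ in the support of $f_{n,j}$. For a word $s = (j_1,\dots,j_n)$, put $f_s = f_{1,j_1}\cdots f_{n,j_n}$ and $y_s = y_{n,j_n}$. Let $f_\emptyset = 1$. Then $f_s = \sum_j f_{sj}$, where $sj$ is the word $s$ followed by $j$.

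Repeated use of Proposition~\ref{prop:projections} gives projections $p_s \in \M$ with
\begin{equation}
p_\emptyset = 1, \qquad p_s = \sum_j p_{sj}, \qquad \tau(p_s) = \tau(\phi(f_s)) \quad (\tau \in X).
\end{equation}
Indeed, we split the $p_{sj}$ off $p_s$ one at a time, and the last remainder has the correct trace. Define unital $^*$-homomorphisms $\psi_n:C(Y) \to \M$ with finite-dimensional range by
\begin{equation}
\psi_n(f) = \sum_{|s| = n} f(y_s)p_s.
\end{equation}

Suppose that $|s| = n$ and $p_{sj} \neq 0$. Then some $\tau \in X$ is non-zero on $p_{sj}$, so $f_{sj} \neq 0$. The supports of $f_{n,j_n}$ and $f_{n+1,j}$ therefore meet, and $d(y_s,y_{sj}) < 2^{1-n}$. It follows that $(\psi_n(f))_n$ is norm Cauchy for every Lipschitz function $f$. By density, $\psi_n$ converges in point-norm to a unital $^*$-homomorphism $\psi$. For $\tau \in X$ and $f \in C(Y)$, we have
\begin{equation}
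\tau(\psi(f)) = \lim_{n\to\infty}\tau\Big(\phi\Big(\sum_j f(y_{n,j})f_{n,j}\Big)\Big) = \tau(\phi(f)).
\end{equation}
By Theorem~\ref{thm:classification}, $\phi$ is a point-norm limit of unitary conjugates of $\psi$, and hence of unitary conjugates of the $\psi_n$.

Taking $Y$ to be the circle shows that every unitary in $\M$ is a norm limit of unitaries with finite spectrum. So the unitary group is connected. The matrix amplifications of $(\M,X)$ are again factorial, of type II$_1$, and have CPoU (\cite[Proposition~6.14]{TC}). Their unitary groups are therefore connected as well, and $K_1(\M) = 0$.
\end{proof}

We finish with the C$^*$-algebraic characterisation of the McDuff property.

\begin{theorem}[Theorem~\ref{thm:mcduff}]
For a tracially complete C$^*$-algebra $(\M,X)$, conditions (i)--(iv) of Theorem~\ref{thm:mcduff} are equivalent.
\end{theorem}
\begin{proof}
The implication (i)$\Rightarrow$(ii) is Theorem~\ref{thm:commutant}.

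(ii)$\Rightarrow$(iii). Since $\Q$ embeds unitally in $\RR$, for every finite $F \subseteq \M$ and $\eps > 0$ there is a unital embedding $\theta:\Q \to \M$ with $\|[\theta(d),x]\| \leq 2\eps\|d\|$ for all $d \in \Q$ and $x \in F$. Let $B_0 \subseteq \M$ be a separable unital C$^*$-subalgebra. Given $B_n$, fix a dense sequence in it. For each $m$, choose such an embedding for the first $m$ terms and $\eps = 1/m$. Let $B_{n+1}$ be generated by $B_n$ and the ranges of these embeddings. The closure of $\bigcup_n B_n$ is separable, contains $B_0$, and is $\Q$-stable by the criterion in Section~\ref{subsec:mcduff}.

(iii)$\Rightarrow$(iv). This holds because $\Q \cong \Q \otimes \Z$.

(iv)$\Rightarrow$(i). Fix $k$, $F$ and $\delta$. The weak closure of $\Z$ with respect to its unique trace $\tau_\Z$ is a II$_1$ factor, and so contains $M_k$ unitally. By the theorems of Kaplansky and Choi--Effros, there is a unital completely positive map $\rho:M_k \to \Z$ with $\|\rho(bc) - \rho(b)\rho(c)\|_{2,\tau_\Z} < \delta$ for all contractions $b,c \in M_k$.

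Choose a separable $\Z$-stable C$^*$-subalgebra $B \subseteq \M$ containing $F$ and $1$. The image under $\rho$ of the unit ball of $M_k$ is compact. So the criterion in Section~\ref{subsec:mcduff} gives a unital $^*$-homomorphism $\theta:\Z \to B$ with $\|[\theta(\rho(b)),x]\| < \delta$ for all contractions $b \in M_k$ and all $x \in F$. Every $\tau \in X$ satisfies $\tau \circ \theta = \tau_\Z$. Hence $\theta \circ \rho$ is an $(F,\delta)$-copy of $M_k$.
\end{proof}

\end{document}
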